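# Simple non-uniform lattices on exotic Euclidean buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime power $q$ and each of the types $\tilde A_2$, $\tilde C_2$, $\tilde G_2$, we construct continuum many finitely generated simple groups that are non-uniform lattices on exotic buildings of order $q$. The groups are obtained by perturbing the Chevalley commutator relations over $\mathbb F_q[t]$. The same method shows that the coordinate ring of an $A_2$-graded group need not be alternative.

## 1. Introduction

A *lattice on* a locally finite building $X$ is a group $\Gamma\le \operatorname{Aut}(X)$ with finite stabilisers such that $\sum_c 1/|\Gamma_c|<\infty$, where $c$ runs over orbit representatives of maximal simplices. It is *uniform* if $\Gamma\backslash X$ is compact. An irreducible two-dimensional Euclidean building is *exotic* if it is not a Bruhat–Tits building. It has *order* $q$ if every edge lies in $q+1$ triangles.

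### Previous results

- Many uniform lattices on exotic buildings are known, including Kantor's example of type $\tilde G_2$ [Ka]. Bader, Caprace and Lécureux review them and note that "no exotic example with a non-uniform lattice is known" [BCL, §1.3]. They conjecture that lattices on exotic $\tilde A_2$-buildings are virtually simple [BCL, Conjecture 1.5].
- A normal subgroup theorem for uniform lattices is due to Bader, Furman and Lécureux in type $\tilde A_2$ [BFL], and to Lécureux and Witzel in all three types [LW].
- Titz Mite and Witzel found, by computer search, five uniform $\tilde C_2$-lattices with $q\in\{2,3\}$ that are not residually finite [TW]. By [LW] they are virtually simple.

To our knowledge, no non-uniform lattice on an exotic building was known. Nor was any simple lattice known in type $\tilde A_2$ or $\tilde G_2$, or in type $\tilde C_2$ with $q>3$.

### New results

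**Theorem A.** *Fix a prime power $q$ and one of the types $\tilde A_2,\tilde C_2,\tilde G_2$. There are $2^{\aleph_0}$ pairwise non-isomorphic finitely generated simple groups, each of which is a non-uniform lattice on an exotic building of that type and of order $q$.*

Here "non-uniform" refers to the action on the building. We do not determine $\operatorname{Aut}(X)$, and we do not claim that it is non-discrete or cocompact. The conjecture of [BCL] in general remains open.

The second result concerns root graded groups. In the crystallographic types of rank at least three, the possible coordinate structures are known [Wi, Vo, DW]. Every $A_2$-graded group is coordinatised by a nonassociative ring, and Faulkner showed that all alternative rings occur [Fa]. Whether any other ring occurs is left open in [Wi, Preface].

**Theorem B.** *The free unital nonassociative algebra on any set, over any field, coordinatises an $A_2$-graded group. In particular, no nontrivial polynomial identity holds in all coordinate rings of $A_2$-graded groups.*

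### Method

Our approach has some resemblance to the construction of $G_2$- and $F_4$-graded groups by De Medts and Wiedemann [DW]. They coordinatise each root space separately, at first without requiring Weyl elements. They refine a rank two grading along a projection of root systems $F_4\to G_2\cup\{0\}$. They realise the group on an object built from the coordinates, and they define the part lying over $0$ through its action.

The analogue here is the projection $(\gamma,n)\mapsto\gamma$ from affine roots to roots. Their object is a Lie algebra, whereas ours is a building. Its existence depends only on the leading terms of the commutator relations, so the lower terms can be used to force simplicity.

The unperturbed amalgams go back to Soulé [So] and Tits [Ti2]. Bischof [Bi] varied commutator relations in the hyperbolic type $(4,4,4)$ over $\mathbb F_2$. Finding root elements in a normal subgroup is the classical strategy for $\mathrm{SL}_n$ [BMS]. It normally relies on linear algebra over the field of fractions, and Section 3 provides a geometric substitute.

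## 2. The groups and their buildings

### The presentation

Let $k=\mathbb F_q$. For $a\in k[t]$, let $a[s]$ be the coefficient of $t^s$, taken to be zero unless $s$ is a non-negative integer. We put $\deg 0=-\infty$ and $[g,g']=gg'g^{-1}g'^{-1}$.

Let $\Phi$ be a root system of type $A_2$, $C_2$ or $G_2$, consisting of $2m$ linear forms on a Euclidean plane $\Sigma$. In type $A_2$ all roots count as long. The walls $\{\gamma=n\}$, for $\gamma\in\Phi$ and $n\in\mathbb Z$, cut $\Sigma$ into triangles called *alcoves*. A Weyl chamber $C$ has a positive system $\Pi_C$, simple roots $\alpha_C,\beta_C$ with $\beta_C$ long, and a highest root $\theta_C$. We omit the subscript when $C$ is clear.

Fix a Weyl chamber $C_+$ and a point $o$ with $-1<\gamma(o)<0$ for all $\gamma\in\Pi_{C_+}$. Put
$$R_\gamma=\operatorname{span}_k\{t^n: n\in\mathbb Z,\ n>\gamma(o)\}.$$
Thus $R_\gamma=k[t]$ for $\gamma\in\Pi_{C_+}$, and $R_\gamma=tk[t]$ otherwise.

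Let $\mathbf G$ be the simply connected Chevalley group of type $\Phi$, with root elements $e_\gamma(a)$. For linearly independent roots, the Chevalley formula [Ca, §5.2] reads
$$[e_\gamma(a),e_\delta(b)]=\prod_{i,j\ge1}e_{i\gamma+j\delta}(c_{\gamma\delta ij}\,a^ib^j).\tag{1}$$
For a base $(\alpha,\beta)$ the right side is
$$e_{\alpha+\beta}(\pm ab)\,e_{2\alpha+\beta}(\pm a^2b)\,e_{3\alpha+\beta}(\pm a^3b)\,e_{3\alpha+2\beta}(c_{\alpha\beta32}\,a^3b^2),$$
where factors not indexed by roots are omitted.

A *twist* is a family $f=(f_{C,i})$, indexed by Weyl chambers $C$ and integers $i\ge2$, with $f_{C,i}\in R_{\theta_C}$ and $\deg f_{C,i}<i$. It defines bilinear maps
$$\varphi_C(a,b)=\sum_{i\ge2}a[i^2]\,b[i^2]\,f_{C,i}.$$

Let $\Gamma=\Gamma_f$ be the group with generators $x_\gamma(a)$, for $\gamma\in\Phi$ and $a\in R_\gamma$, and the following relations.

- **(R1)** $x_\gamma(a)x_\gamma(b)=x_\gamma(a+b)$.
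- **(R2)** Relation (1), with $x$ in place of $e$, for linearly independent $\gamma,\delta$ that do not form a base of $\Phi$.
- **(R3)** For each $C$, relation (1) for $(\alpha_C,\beta_C)$, with $x$ in place of $e$ and with the right side multiplied by $x_{\theta_C}(\varphi_C(a,b))$.

### Finite subgroups

Fix $C$. The set $U_C^0=\prod_{\gamma\in\Pi_C}e_\gamma(R_\gamma)$ is a subgroup of $\mathbf G(k[t])$. The coordinates $\pi_\alpha,\pi_\beta$ at the simple roots are homomorphisms on it, and they vanish on the central subgroup $e_\theta(R_\theta)$. A biadditive map is a 2-cocycle, so
$$u*u'=uu'\,e_\theta\bigl(\varphi_C(\pi_\alpha u,\pi_\beta u')\bigr)$$
defines a new nilpotent group $U_C^*$ on the same set. The product is unchanged on $\ker\pi_\alpha$ and on $\ker\pi_\beta$. In $U_C^*$ the elements $e_\gamma(a)$ with $\gamma\in\Pi_C$ satisfy (R1)–(R3).

For $y\in\Sigma$ put
$$R_\gamma(y)=\{a\in R_\gamma:\deg a\le\gamma(y)\},\qquad 
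\ell(y)=\#\{(\gamma,n)\in\Phi\times\mathbb Z:\gamma(o)<n\le\gamma(y)\}.$$
If $y$ is interior to an alcove, then $\ell(y)$ is the number of walls separating $y$ from $o$. If $a\in R_\alpha(y)$ and $b\in R_\beta(y)$ are nonzero, then $\alpha(y),\beta(y)\ge0$, and hence
$$\deg\varphi_C(a,b)<\deg a+\deg b\le\alpha(y)+\beta(y)\le\theta(y).\tag{2}$$
So if the left side of a relation involves only generators $x_\gamma(a)$ with $a\in R_\gamma(y)$, the same is true of its right side. Let $U_y$ be the abstract group with these generators and these relations.

**Lemma 2.1.** *We have $|U_y|=q^{\ell(y)}$. If $\Pi_C$ contains every $\gamma$ with $R_\gamma(y)\ne0$, then $x_\gamma(a)\mapsto e_\gamma(a)$ embeds $U_y$ in $U_C^*$.*

*Proof.* Any $C$ whose closure contains $y-o$ satisfies the hypothesis. Given any $C$ satisfying it, order $\Pi_C$ by height, with $\beta$ first. The relations express each element of $U_y$ as an ordered product $\prod x_\gamma(a_\gamma)$ with $a_\gamma\in R_\gamma(y)$. Its image in $U_C^*$ is the ordinary product $\prod e_\gamma(a_\gamma)$, and these $q^{\ell(y)}$ products are distinct. ∎

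The group $U_y$ depends only on the open simplex $\tau$ containing $y$, and we also write it as $U_\tau$. If $\tau'$ is a face of $\tau$, then Lemma 2.1 shows that the natural map $U_\tau\to U_{\tau'}$ is injective. We thus have a simple complex of groups over $\Sigma$.

Its direct limit is $\Gamma$. Indeed, a generator $x_\gamma(a)$ occurs over the connected set $\{\gamma\ge\deg a\}$. Each relation occurs somewhere, because two linearly independent roots can be made large simultaneously.

### The building

We use two standard theorems.

**Developability** [BH, II.12.28]. Let $(G_\tau)$ be a simple complex of groups over a convex subcomplex $Q\subseteq\Sigma$. The *local link* at a vertex $v$ is the following graph. Its vertices are the cosets in $G_v$ of the groups of the edges at $v$. Its edges are the cosets of the groups of the alcoves at $v$, with lengths given by the angles at $v$. Suppose no local link has a cycle of length less than $2\pi$. Then all $G_\tau$ embed in the direct limit. The limit acts on a CAT(0) complex with these links, in such a way that $Q$ meets each orbit exactly once and $\tau\subseteq Q$ has stabiliser $G_\tau$.

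**Local recognition** [Ti1, Theorem 1]. Suppose a simply connected complex is glued, respecting types, from copies of an alcove. If the link at each vertex of angle $\pi/r$ is a thick generalised $r$-gon, then the complex is a Euclidean building.

**Theorem 2.2.** *For every twist, $\Gamma$ is a type-preserving non-uniform lattice on a building $X$ of type $\tilde\Phi$ and order $q$. The plane $\Sigma$ is an apartment meeting each orbit exactly once, and $\Gamma_y=U_y$ for $y\in\Sigma$. For $a\neq0$,*
$$\operatorname{Fix}(x_\gamma(a))\cap\Sigma=\{\gamma\ge\deg a\}.\tag{3}$$

*Proof.* Let $v$ be a vertex. The set $\Phi_v=\{\gamma:\gamma(v)\in\mathbb Z\}$ is a closed subsystem of rank two, with positive system $\Phi_v^+=\{\gamma\in\Phi_v:\gamma(v)>\gamma(o)\}$. Define
$$\lambda_v:U_v\to\mathbf G(k),\qquad x_\gamma(a)\mapsto e_\gamma(a[\gamma(v)]).$$
For $a\in R_\gamma(v)$ and $b\in R_\delta(v)$ we have
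$$(a^ib^j)[(i\gamma+j\delta)(v)]=a[\gamma(v)]^i\,b[\delta(v)]^j.$$
By (2), the extra factor in (R3) maps to $1$. Hence $\lambda_v$ is a homomorphism. Its image is $\bar U=\prod_{\gamma\in\Phi_v^+}e_\gamma(k)$.

Let $\Delta_v$ be the spherical building of the split reductive subgroup of $\mathbf G$ over $k$ with root system $\Phi_v$. Its standard apartment is the link of $v$ in $\Sigma$. By the Bruhat decomposition, this apartment meets each $\bar U$-orbit exactly once. The stabiliser $\bar U_\tau$ of the face given by a simplex $\tau\ni v$ is the product of those $e_\gamma(k)$, $\gamma\in\Phi_v^+$, for which $\gamma\ge\gamma(v)$ on $\tau$.

We have $\lambda_v(U_\tau)=\bar U_\tau$, and Lemma 2.1 gives $[U_v:U_\tau]=[\bar U:\bar U_\tau]$. Therefore $U_\tau=\lambda_v^{-1}(\bar U_\tau)$, and the local link at $v$ is $\Delta_v$. The two quoted theorems now give the building $X$ and the action. The quotient map $X\to\Sigma$ is a 1-Lipschitz retraction, so $\Sigma$ is a flat and hence an apartment.

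Since $U_o=1$, the action is faithful. The covolume is $\sum_c q^{-\ell(c)}$, summed over the alcoves of $\Sigma$. It is finite because the number of alcoves with $\ell(c)=n$ grows linearly. The quotient $\Sigma$ is not compact.

Finally, $x_\gamma(a)$ fixes the half-plane in (3). At a vertex $v$ of the bounding wall, its image under $\lambda_v$ is a nontrivial element of $e_\gamma(k)$. So it fixes no simplex of $\Sigma$ at $v$ on the other side of the wall. Fixed sets are convex, and (3) follows. ∎

We extend $\ell$ to $X$ by $\ell(y)=\log_q|\Gamma_y|$.

## 3. Cusps

We use the complete apartment system of $X$ and the following standard facts [AB, Ch. 11; We, Ch. 11].

The boundary $\partial X$ is a generalised $m$-gon. From now on, *chamber* means a chamber of $\partial X$. Two sectors represent the same chamber exactly when they share a subsector. Any two chambers lie in the boundary of an apartment, and this apartment is unique if they are opposite.

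For a vertex $\xi$ of $\partial X$, the *panel tree* $T_\xi$ is the space of rays towards $\xi$, two rays being identified if they share a subray. It is a $(q+1)$-regular tree whose ends are the chambers containing $\xi$. We write $y\mapsto\bar y$ for the projection $X\to T_\xi$.

A *cusp* is a $\Gamma$-translate of a Weyl chamber of $\Sigma$. An element is *elliptic* if it fixes a point of $X$. For a chamber $D$, let $U_D$ be the set of elliptic elements of $\Gamma$ fixing $D$. These are exactly the elements that fix pointwise some sector representing $D$, so $U_D$ is a group.

For a Weyl chamber $C$ we have $U_C=\bigcup_{y\in o+C}U_y$. Thus $U_C$ is generated by the root groups $x_\gamma(R_\gamma)$ with $\gamma\in\Pi_C$, and Lemma 2.1 identifies it with $U_C^*$.

**Lemma 3.1.** *Let $\xi$ be a vertex at infinity of a Weyl chamber $C$, and let $\varepsilon$ be the simple root of $C$ vanishing on $\xi$. Let $L\subset T_\xi$ be the image of $\Sigma$, a line with coordinate $\varepsilon$. Let $h$ be a Busemann function of $\xi$.*

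*(a) The stabiliser in $U_C$ of a point of $L$ with coordinate $s\ge0$ induces at most $q^{s+1}$ automorphisms of $T_\xi$.*

*(b) Let $(y_s)_{s\ge0}$ be a path in $X$ with $h(y_s)=h(o)$ whose projection to $T_\xi$ is a geodesic ray. If $y_s\notin\Gamma o$ for all large $s$, then the end of this ray is a cusp.*

*Proof.* Let $V$ be generated by the root groups of the roots positive on $\xi$. Let $P$ be generated by $V$ and the root groups of $\pm\varepsilon$. By the relations, $V$ is normal in $P$. Each generator of $P$ fixes a ray towards $\xi$, so $P$ fixes $\xi$ and preserves $h$.

An element of $P$ that fixes a point of $L$ maps a ray of $\Sigma$ into $\Sigma$, and hence fixes that ray pointwise. By (3), $x_{\pm\varepsilon}(a)$ therefore fixes exactly the points of $L$ with $\pm\varepsilon\ge\deg a$.

At a vertex $\varepsilon=n$ of $L$, call the edge of $L$ leading away from $\bar o$ *outward*. Consider the group $x_\varepsilon(kt^n)$ if $n>\varepsilon(o)$, and the group $x_{-\varepsilon}(kt^{-n})$ otherwise. It has order $q$ and fixes the outward half-line. Its nontrivial elements move the other edge of $L$ at this vertex. So it is transitive on the $q$ non-outward edges there.

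It follows that $PL=T_\xi$. The normal subgroup $V$ fixes $L$ pointwise, so it acts trivially on $T_\xi$. Since $U_C=V\,x_\varepsilon(R_\varepsilon)$, part (a) follows.

For (b), we first show that
$$\bar y=\bar o\ \text{ and }\ h(y)=h(o)\quad\Longrightarrow\quad y\in\Gamma o.\tag{4}$$
The rays from $y$ and $o$ towards $\xi$ share a subray. Choose a non-initial point $z$ of this subray that is interior to an alcove $c\subset\Sigma$. Let $c_0$ be the alcove containing $o$.

Exactly $q^{\ell(c)}$ alcoves have the same Weyl distance from $c$ as $c_0$. The group $U_c$ has order $q^{\ell(c)}$, and $c_0$ has trivial stabiliser. Hence $U_c$ is transitive on these alcoves.

The segments $[z,y]$ and $[z,o]$ have the same length and the same initial part. So the building retraction onto $\Sigma$ centred at $c$ sends $y$ to $o$. Thus $y\in U_c\,o$, proving (4).

By (4), a tail of the ray $(\bar y_s)$ avoids $P\bar o$. On the other hand, a geodesic ray that starts along a non-outward edge at a vertex of $L$ must meet $P\bar o$. To see this, use the transitive groups above to move its successive edges into $L$. Each step fixes the part already traversed, and after finitely many steps the ray passes through $\bar o$.

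Now let the tail start at a vertex, and translate it by $P$ so that this vertex lies in $L$. It must then take the outward edge at every step. So it stays in $L$ and ends at a Weyl chamber. ∎

Given an apartment $A$, choose a type-preserving identification with $\Sigma$, so that roots become functions on $A$. For a chamber $D$ of $\partial A$, let $\rho_D$ be the sum of the roots positive on $D$.

**Lemma 3.2.** *Let $D\subset\partial A$ be a cusp. Then $\ell(y)\ge\rho_D(y)-O(1)$ for all $y\in A$. Moreover, $\Gamma_y\le U_D$ for all $y$ in some sector of $A$ representing $D$.*

*Proof.* Write $D=gC$ with $C$ a Weyl chamber. Then $A\cap g(o+C)$ contains a sector. On this sector, $\Gamma_z\le U_D$, and the definition of $\ell$ gives $\ell(z)=\rho_D(z)+O(1)$.

Given $y\in A$, choose $z$ in this sector with $z-y$ in the cone of $D$. Alcoves containing $y$ and $z$ are at gallery distance at most $\rho_D(z)-\rho_D(y)+O(1)$. The values of $\ell$ on adjacent alcoves differ by at most $1$, and its values on one closed alcove differ by at most $m$. The inequality follows. ∎

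**Proposition 3.3.** *A minimal gallery $C_0,\dots,C_r$ joining two cusps consists of cusps.*

*Proof.* By induction on $r$, it suffices to show that $C_1$ is a cusp. We may assume that $C_0$ is a Weyl chamber. Let $\xi=C_0\cap C_1$, and let $h$ be a Busemann function of $\xi$.

Choose an apartment $A$ whose boundary contains $C_0$ and $C_r$, and hence the whole gallery. Let $\varepsilon$ be the root of $A$ that vanishes on $\xi$ and is positive on $C_1$. By minimality it is positive on $C_r$, so $\rho_{C_r}(\varepsilon^\vee)>0$.

Take $y_0\in A$ with $h(y_0)=h(o)$, and put $y_s=y_0+s\varepsilon^\vee$. This ray is perpendicular to $\xi$, so $h$ is constant on it. Its projection to $T_\xi$ is a geodesic ray ending at $C_1$. Lemma 3.2 gives $\ell(y_s)\to\infty$, whereas $\ell$ vanishes on $\Gamma o$. Now apply Lemma 3.1(b). ∎

The next statement is a weak Moufang property for cusps.

**Proposition 3.4.** *Let $\Gamma_0\le\Gamma$ have finite index. Let $C_0,\dots,C_r$ be a minimal gallery of cusps with $r\ge1$, and put $\xi_j=C_{j-1}\cap C_j$. Then some elliptic $u\in\Gamma_0$ moves $C_0$, fixes $C_1,\dots,C_r$, and fixes every chamber containing one of $\xi_2,\dots,\xi_r$.*

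*Proof.* Each vertex of a cusp lies in at least two cusps. So we may extend the gallery and assume $r=m$. Let $A$ be the apartment determined by the opposite chambers $C_0$ and $C_m$. Let $\varepsilon_j$ be the root of $A$ that is positive on $C_j$ and negative on $C_{j-1}$. Then $\rho_{C_m}=\varepsilon_1+\dots+\varepsilon_m$.

Let $y$ tend to infinity along a ray of $A$ pointing into the interior of $C_m$. All $\varepsilon_j(y)$ tend to infinity. By Lemma 3.2, the group $H_m=\Gamma_y$ eventually lies in $U_{C_m}$.

For $j=m,\dots,2$, let $H_{j-1}$ be the kernel of the action of $H_j$ on $T_{\xi_j}$. It fixes every chamber containing $\xi_j$. Hence $H_{j-1}\le U_{C_{j-1}}$, and the recursion can continue.

Write $C_j=gC$ with $C$ a Weyl chamber. The images of $A$ and $g\Sigma$ in $T_{\xi_j}$ share a ray ending at $C_j$. On this ray their coordinates differ by a constant, and the projection of $y$ eventually lies on it. Lemma 3.1(a) therefore gives
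$$[H_j:H_{j-1}]\le q^{\varepsilon_j(y)+O(1)}.$$
Together with Lemma 3.2, this yields
$$\log_q|H_1|\ \ge\ \rho_{C_m}(y)-\sum_{j=2}^m\varepsilon_j(y)-O(1)\ =\ \varepsilon_1(y)-O(1).$$
Thus $|H_1\cap\Gamma_0|\to\infty$.

An element of $H_1$ that fixes $C_0$ preserves $A$ and fixes a sector of $A$ pointwise. It therefore fixes $A$ pointwise. Only finitely many elements of $\Gamma$ do so. Hence, for $y$ far enough out, some element of $H_1\cap\Gamma_0$ moves $C_0$. ∎

**Proposition 3.5.** *Let $N\ne1$ be a subgroup of $\Gamma$ normalised by a finite-index subgroup $\Gamma_0$. Then $N\cap U_C\ne1$ for some Weyl chamber $C$.*

*Proof.* Take $1\ne g\in N$. If $g$ fixed every Weyl chamber, it would preserve $\Sigma$. It would then fix $o$ and be trivial. So $gC\ne C$ for some Weyl chamber $C$.

Apply Propositions 3.3 and 3.4 to a minimal gallery from $C$ to $gC$. We obtain $u\in\Gamma_0$ that fixes $gC$ and a vertex $\xi$ of $C$, but moves $C$. Put
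$$n=u\,(g^{-1}u^{-1}g)\in N.$$
The second factor fixes $C$. Hence $n\xi=\xi$ and $nC\ne C$.

Let $\eta$ be the other vertex of $C$. Choose a cusp $D\ne nC$ containing $n\eta$, and a cusp $D'\ne C$ containing $\eta$. The gallery $D,nC,C,D'$ crosses the distinct vertices $n\eta,\xi,\eta$. It has length $3\le m$, so it is minimal.

Proposition 3.4 gives an elliptic $w\in\Gamma_0$ that moves $D$ and fixes all chambers containing $\xi$ or $\eta$. Then $nwn^{-1}$ is elliptic and fixes all chambers containing $\xi$ or $n\eta$. In particular it fixes $D$, so it differs from $w$. Both elements lie in $U_C$. Hence $1\ne[n,w]\in N\cap U_C$. ∎

## 4. Simplicity

Let $S=S_f$ be the normal closure in $\Gamma$ of the long root groups. In type $A_2$ we have $S=\Gamma$. Put $\kappa=t^4(t-1)$ and $J=\kappa k[t]$.

**Lemma 4.1.** *The group $S$ contains $x_\gamma(J)$ for every $\gamma$, and it has finite index in $\Gamma$.*

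*Proof.* We may assume that $\Phi$ has short roots. The left side of (R3) always lies in $S$. In type $C_2$, taking $a=t$ gives $x_{\alpha+\beta}(t^2k[t])\subseteq S$.

In type $G_2$, we obtain $x_{\alpha+\beta}(\pm ab)\,x_{2\alpha+\beta}(\pm a^2b)\in S$. For $c\in tk[t]$, compare $(a,b)=(t,tc)$ with $(a,b)=(t^2,c)$. The first factors agree, so $x_{2\alpha+\beta}((t^4-t^3)c)\in S$. Letting the base vary proves the first assertion.

Now let $\varepsilon\notin\Pi_{C_+}$ be short. There is a base $(\alpha,\beta)$ with $\varepsilon=\alpha+\beta$ and $\alpha\in\Pi_{C_+}$. Indeed, the two candidates for $\alpha$ sum to $0$ in type $C_2$, and to $-\varepsilon$ in type $G_2$.

Apply (R3) with $a=1$. Modulo $S$, the root group of $\varepsilon$ is trivial in type $C_2$. In type $G_2$ it lies, modulo $S$, in the root group of $\varepsilon+\alpha$, which has greater height with respect to $C_+$. By descending induction on height, $\Gamma=SU_{C_+}$. Finally, $U_{C_+}$ is a product of $m$ root groups, each with finite image in $\Gamma/S$. ∎

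Call the twist *rich* if, for every $C$, each element of $R_{\theta_C}$ equals $f_{C,i}$ for infinitely many even $i$ and for infinitely many odd $i$. These countably many requirements can be met while leaving infinitely many entries free. So there are $2^{\aleph_0}$ rich twists.

**Lemma 4.2.** *Let $f$ be rich. Suppose that $N\le\Gamma$ is normalised by $S$ and that $N\cap U_C\ne1$ for some Weyl chamber $C$. Then $N$ contains every long root group.*

*Proof.* Call a polynomial $a$ *plain* if $a[i^2]=0$ for all $i\ge2$. The extra factor in (R3) vanishes when either argument is plain. Let $\mathcal P$ be the space of plain elements of $J$. By Lemma 4.1, every $x_\gamma(J)$ normalises $N$.

The set $E=\{j\ge0:\kappa t^j\in\mathcal P\}$ has density one. So for each fixed $r\ge2$, every large integer is a sum of $r$ elements of $E$. Every large integer also has the form $2j+j'$ with $j,j'\in E$.

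*Step 1: a central element.* Start with a nontrivial element of $N\cap U_C$. Whenever it fails to commute with some $x_\gamma(c)$, where $\gamma\in\Pi_C$ and $c\in\mathcal P$, replace it by the commutator. Since $U_C$ is nilpotent, we reach $1\ne z\in N\cap U_C$ commuting with all these elements.

Multiplication by $e_\gamma(c)$ on either side is the same in $U_C^*$ and in $U_C^0$. Since $\mathcal P$ is infinite, these elements generate a Zariski dense subgroup of a maximal unipotent subgroup of $\mathbf G$. So $z$, viewed in $U_C^0$, is central in that unipotent group. By (1), in every characteristic,
$$z=x_\sigma(a)\,x_\theta(b),$$
where $\sigma$ is the highest short root. In type $A_2$ the first factor is absent.

*Step 2: many long root elements.* We prove the following statement.

> $(*)$ For each long root $\gamma$ there is $b\ne0$ such that $x_\gamma(bt^{2j})\in N$ for all $j\ge0$. In types $A_2$ and $G_2$, there is a nonzero ideal $I$ of $k[t]$ with $x_\gamma(I)\subseteq N$ for all long $\gamma$.

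Consider first types $A_2$ and $G_2$. Here $N$ contains a nontrivial long root element. This is clear in type $A_2$. In type $G_2$, take $0\ne c\in\mathcal P$. If $b\ne0$, use
$$[z,x_{-\beta}(c)]=x_{\theta-\beta}(\pm bc).$$
If $b=0$, choose a base $(\sigma,\delta)$ and use
$$[[z,x_\delta(c)],x_\delta(c)]=x_{3\sigma+2\delta}(\pm a^3c^2).$$

The long roots form a hexagon. If $x_\gamma(b)\in N$ and $\gamma'$ is a neighbour of $\gamma$ in this hexagon, then a commutator gives $x_{\gamma'}(bc)\in N$ for all $c\in\mathcal P$. Follow a walk of length $r\ge2$ to any given long root, using scalar multiples of $\kappa t^j$ with $j\in E$. The resulting parameters span a space containing $b\kappa^rt^Mk[t]$ for some $M$. Intersecting six such ideals gives $I$, and $(*)$ follows.

Now consider type $C_2$. Fix distinct nonzero $c,c'\in\mathcal P$, and put $\mu=cc'(c-c')\neq0$. Take any base $(\alpha,\beta)$, with $\sigma=\alpha+\beta$ and $\theta=2\alpha+\beta$. The root group of $\theta$ commutes with those of $\sigma$, $\alpha$ and $\pm\beta$. Two applications of (R3) give
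$$\bigl[[x_\sigma(a)x_\theta(b),\,x_{-\beta}(c)],\,x_\beta(c')\bigr]=x_\sigma(\pm acc')\,x_\theta(\pm a^2c^2c').$$
The signs do not depend on the parameters. Interchanging $c$ and $c'$ and dividing, we obtain
$$x_\sigma(a)x_\theta(b)\in N\quad\Longrightarrow\quad x_\theta(\mu a^2)\in N.\tag{5}$$
So either $z$ is itself a nontrivial long root element, or (5) produces one in $N$.

Suppose $x_\beta(b)\in N$. Take its commutator with $x_\alpha(\kappa t^j)$, where $j\in E$, and apply (5). This gives
$$x_\theta(\mu\kappa^2b^2t^{2j})\in N,$$
where $\theta$ can be either long root orthogonal to $\beta$. It follows that $N$ meets all four long root groups nontrivially. Applying the same step twice, from $\beta$ to $\theta$ and back, gives
$$x_\beta(\mu^3\kappa^6b^4t^{4j+2j'})\in N\qquad(j,j'\in E).$$
The exponents $4j+2j'$ include all large even integers. This proves $(*)$.

*Step 3: using the twist.* Let $C$ now be any Weyl chamber, and let $p\in R_\theta$. Choose $b$ as in $(*)$ for the root $\beta$, with $b\in I$ in type $G_2$. By richness there is $i\ge4$ such that $f_{C,i}=p$ and $n=i^2$ satisfies $n\ge\deg b$ and $n\equiv\deg b\pmod 2$. After multiplying $b$ by an even power of $t$, we may assume $\deg b=n$. Put
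$$a_r=b[n]^{-1}\kappa\,t^{\,n-9+2r}\quad(r=0,1,2),\qquad b_0=t^6b,\quad b_1=-(t^2+t^4)b,\quad b_2=b.$$
Then $a_r\in J$ and $x_\beta(b_r)\in N$. Direct calculation gives
$$\sum_r a_rb_r=0,\qquad\sum_r a_r^2b_r=0.$$
The polynomials $a_0$ and $a_1$ are plain, and $\varphi_C(a_2,b_2)=p$.

Consider the element $\prod_r[x_\alpha(a_r),x_\beta(b_r)]$ of $N$. In types $A_2$ and $C_2$, (R3) shows that it equals $x_\theta(p)$.

In type $G_2$, put $K=x_{3\alpha+\beta}(I)\,x_\theta(I)\subseteq N$. This group commutes with all factors on the right of (R3), and it contains the long root factors coming from (1). Modulo $K$, the short root factors commute and cancel. So the product lies in $Kx_\theta(p)$.

In every case $x_\theta(p)\in N$. Each long root is the highest root of some Weyl chamber, so the lemma follows. ∎

**Theorem 4.3.** *If $f$ is rich, then every nontrivial subgroup $N\le\Gamma$ normalised by $S$ contains $S$. In particular, $S$ is simple and has trivial centraliser in $\Gamma$.*

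*Proof.* Every conjugate of $N$ is normalised by $S$. By Lemma 4.1, Proposition 3.5 and Lemma 4.2, every conjugate of $N$ contains all long root groups. Hence $N\supseteq S$, and $S$ is simple. Since $S$ is infinite, it is not abelian. Its centraliser therefore does not contain $S$, and must be trivial. ∎

**Lemma 4.4.** *The finitely many elements $x_\gamma(a)$ with $\deg a\le3$ generate $\Gamma_f$. Each $x_\gamma(a)$ is given by a word in them that does not depend on $f$.*

*Proof.* We obtain $x_\gamma(ct^n)$, for $c\in k$, by induction on $n\ge4$. Every relation used has an argument equal to $t$ or $t^2$. These are plain, so the relation does not depend on $f$.

In types $A_2$ and $G_2$, write a long root as a sum $\delta+\delta'$ of long roots and use $[x_\delta(t),x_{\delta'}(ct^{n-1})]$. This yields all long root elements. In type $G_2$, the relation for $[x_\alpha(t),x_\beta(ct^{n-2})]$ then yields $x_{2\alpha+\beta}(ct^n)$ inductively.

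In type $C_2$, the relations for $[x_\alpha(t),x_\beta(ct^{n-2})]$ and $[x_\alpha(t^2),x_\beta(ct^{n-3})]$ express $x_\theta(ct^n)$ and $x_\theta(ct^{n+1})$ through elements of degree less than $n$. The relation for $[x_\alpha(t),x_\beta(ct^{n-1})]$ then yields $x_{\alpha+\beta}(ct^n)$. ∎

### Proof of Theorem A

Let $f$ be rich. By Theorems 2.2 and 4.3 and Lemmas 4.1 and 4.4, $S_f$ is an infinite finitely generated simple group and a non-uniform lattice on $X$.

Suppose $X$ were a Bruhat–Tits building over a local field $F$. Then $\operatorname{Aut}(X)$ would have a linear normal subgroup whose quotient embeds in the profinite group $\operatorname{Aut}(F)$ [BCL, §1.1]. An infinite simple group maps trivially to a profinite group, so $S_f$ would be linear. This contradicts Malcev's theorem that finitely generated linear groups are residually finite. Hence $X$ is exotic.

It remains to count isomorphism classes. Fix a finitely generated group $S$, so that $\operatorname{Aut}(S)$ is countable. By Theorem 4.3, an isomorphism $S_f\cong S$ gives an embedding $\Gamma_f\to\operatorname{Aut}(S)$. There are only countably many possibilities for the images of the generators in Lemma 4.4.

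These images determine the images of all $x_\gamma(a)$, by words independent of $f$. They therefore determine $f$: take $a=b=t^{i^2}$ in (R3) and use the injectivity of $x_\theta$. So each isomorphism class arises from only countably many of the $2^{\aleph_0}$ rich twists. ∎

## 5. $A_2$-graded groups

Following [DW, §1], an *$A_2$-grading* of a group is a generating family of nontrivial subgroups $U_\gamma$, for $\gamma\in A_2$, with three properties.

1. For linearly independent $\gamma,\delta$, the commutator $[U_\gamma,U_\delta]$ lies in $U_{\gamma+\delta}$, and is trivial if $\gamma+\delta$ is not a root.
2. For each $\gamma$, some element of $U_{-\gamma}U_\gamma U_{-\gamma}$ permutes the root groups by conjugation according to the reflection in $\gamma$.
3. If $\gamma$ lies in a positive system $\Pi$, then $U_{-\gamma}\cap\langle U_\delta:\delta\in\Pi\rangle=1$.

A ring $R$ *coordinatises* the grading if there are isomorphisms $x_{ij}:(R,+)\to U_{ij}$ with $[x_{ij}(a),x_{jl}(b)]=x_{il}(ab)$ whenever $\{i,j,l\}=\{1,2,3\}$.

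A free nonassociative algebra with its usual degree satisfies the hypothesis of the next theorem, which therefore implies Theorem B.

**Theorem 5.1.** *Let $R$ be a unital nonassociative algebra over any field $k$. Suppose $R$ is the union of subspaces $k=R_0\subseteq R_1\subseteq\cdots$ whose degree function satisfies $\deg(ab)=\deg a+\deg b$. Then $R$ coordinatises an $A_2$-graded group.*

*Proof.* Take $\Sigma=\mathbb R^3/\mathbb R(1,1,1)$ and $Q=\{y_1\ge y_2\ge y_3\}$. For $y\in Q$ put
$$M_y=\{g\in\operatorname{Mat}_3(R):\deg g_{ij}\le y_i-y_j\}.$$
This algebra is associative. Indeed, if $g_{ij},g'_{jl},g''_{lr}$ are all nonzero, then $y_i\ge y_j\ge y_l\ge y_r$. Two of the four indices coincide, so one of the three entries lies in $k$.

The matrices in $M_y$ are block upper triangular, with diagonal blocks over $k$. Such a matrix is a unit exactly when its diagonal blocks are invertible. The unit groups $G_y$ form a simple complex of groups over $Q$.

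*The local links.* The associated graded algebra $\bar R$ has no zero divisors. Fix a vertex $v$. For $g\in G_v$, let $\bar g_{ij}$ be the class of $g_{ij}$ in $\bar R_{v_i-v_j}$. The map $g\mapsto\bar g$ is multiplicative.

The edges at $v$ have directions $\pm\mathbf e_i$, where the $\mathbf e_i$ are the standard basis vectors. The group of an edge with direction $\mathbf e_i$ consists of those $g$ for which column $i$ of $\bar g$ vanishes off the diagonal. For direction $-\mathbf e_j$ the same holds with row $j$. An alcove at $v$ is spanned by directions $\mathbf e_i,-\mathbf e_j$ with $i\ne j$, and its group is the intersection of the two edge groups. So the local link is bipartite and has no double edges.

Define *points* and *lines* to be the following columns and rows over $\bar R$:
$$(1,0,0)^T,\ (a,1,0)^T,\ (b,c,1)^T;\qquad (0,0,1),\ (0,1,u),\ (1,u,w).$$
A line and a point are incident if their product is zero. Two distinct lines have at most one common point. The only case that is not immediate is that of $(1,u,w)$ and $(1,u',w')$ with $u\ne u'$. There it holds because $(u-u')c=w'-w$ has at most one solution $c$.

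For an edge with direction $\mathbf e_i$, send the coset of $g$ to column $i$ of $\bar g$. For direction $-\mathbf e_j$, send it to row $j$ of $\overline{g^{-1}}$. The last nonzero entry of the column, and the first nonzero entry of the row, lie in a diagonal block. After scaling by $k^\times$ we therefore obtain a point or a line.

For each edge, this map is well defined and injective by the description of the edge group. The direction $\mathbf e_i$ occurs in $Q$ only if $i$ is first in its block, and $-\mathbf e_j$ only if $j$ is last in its block. So different edges have disjoint images. Adjacent cosets map to incident elements, because $\overline{g^{-1}}\,\bar g=1$.

Hence the local link has no 4-cycle, and its girth is at least $6$. By developability, all $G_y$ embed in the direct limit $G$.

*The grading.* The group $G$ contains $G_0=\mathrm{GL}_3(k)$. For $i<j$, the elementary matrix $1+aE_{ij}$ lies in $G_y$ for all $y$ in the convex set $\{y\in Q:y_i-y_j\ge\deg a\}$. It therefore defines a single element $x_{ij}(a)\in G$. Any finitely many of these lie in a common $G_y$. So the maps $x_{ij}$ are injective and satisfy the relations of upper unitriangular matrices.

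Computing in $G_y$ for $y$ far out on the two walls of $Q$, we see that the permutation matrices $(23)$ and $(12)$ conjugate $x_{13}(a)$ to $x_{12}(a)$ and $x_{23}(a)$, respectively. We may therefore consistently define
$$x_{w(1)w(3)}(a)=w\,x_{13}(a)\,w^{-1}\qquad(w\in S_3).$$
Every pair of linearly independent roots lies in a positive system. So all the required commutator relations follow by conjugation, which gives property 1 and the coordinatisation.

For $a\in k$, the element $x_{ij}(a)$ is the usual elementary matrix in $G_0$. Thus $x_{ji}(-1)x_{ij}(1)x_{ji}(-1)$ is a monomial matrix inducing the transposition $(ij)$. Diagonal matrices normalise each root group, so property 2 holds.

For property 3 we may take the standard positive system. Its root groups generate a group $U^+$ in which $x_{13}(1)$ is central. If $x_{21}(a)\in U^+$, then $x_{23}(a)=[x_{21}(a),x_{13}(1)]=1$, so $a=0$. If $x_{32}(a)\in U^+$, then $x_{12}(a)=[x_{13}(1),x_{32}(a)]=1$, so $a=0$. If $x_{31}(a)\in U^+$, then $x_{32}(a)=[x_{31}(a),x_{12}(1)]\in U^+$, and again $a=0$.

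The subgroup of $G$ generated by all $x_{ij}(R)$ is therefore $A_2$-graded and coordinatised by $R$. ∎
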